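\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[mathscr]{eucal}

\title[Compactification of Drinfeld modular varieties]{Normal crossing compactification of Drinfeld modular varieties and iterated shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{MainTheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\gr}{gr}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\sA}{\mathscr A}
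\newcommand{\sC}{\mathscr C}
\newcommand{\sE}{\mathscr E}
\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathscr G}
\newcommand{\sS}{\mathscr S}
\newcommand{\sT}{\mathscr T}
\newcommand{\sEnd}{\mathscr E\mathit{nd}}
\newcommand{\sHom}{\mathscr H\!\mathit{om}}
\newcommand{\Cht}{\overline{\mathrm{Cht}}}
\newcommand{\Mbar}{\overline M}

\begin{document}

\begin{abstract}
For an arbitrary global function field, we show that a Drinfeld modular variety of any rank and level is the complement of a normal crossing divisor in a regular proper algebraic stack with finite diagonal, which is smooth away from the level.
\end{abstract}

\maketitle

\section*{Introduction}

Drinfeld modular varieties play the part of Shimura varieties in the arithmetic of function fields. Let $X$ be a smooth projective geometrically connected curve over $\Fq$ with function field $F$, let $\infty$ be a closed point, and put $A=\Gamma(X\setminus\infty,\mathscr O_X)$. For a finite closed subscheme $N\subset\Spec A$, let $M^r_N$ be the moduli stack of Drinfeld $A$-modules of rank $r$ with Drinfeld level $N$ structure. It is regular, and it is smooth over $U=\Spec A\setminus N$ \cite{D1}. It is not proper when $r\geqslant2$, and one would like to compactify it by a normal crossing divisor without losing these properties.

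General theory does not supply such a model. Resolution of singularities is not available in the dimensions concerned, and it would not give smoothness over all of $U$ in any case. There is a Satake compactification, due to Kapranov \cite{K} for $A=\Fq[T]$ and to Pink \cite{P2} in general, with an integral version by Hartl and Yu \cite{HY}. It is singular in general, and its level covers are wildly ramified along the boundary.

The problem has been solved in two situations. The first is rank two, treated by Drinfeld \cite{D1} and Lehmkuhl \cite{Le}. The second is the polynomial ring $A=\Fq[T]$. Here Pink and Schieder \cite{PS} treated the level $(T)$, and Fukaya, Kato and Sharifi \cite{FKS} constructed toroidal compactifications for all non-trivial levels, following a sketch of Pink \cite{P1} and ideas of Fujiwara. Their method is an iterated Tate uniformization. They leave general $A$ to a sequel, which to our knowledge has not appeared.

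In this article we treat every $A$, by a different method.

\begin{MainTheorem}[=Theorem \ref{main}]
For every $A$, $r$ and $N$, the stack $M^r_N$ is the complement of a strict normal crossing divisor in a regular algebraic stack $\Mbar^r_N$ with finite diagonal, proper and flat over $\Spec A$. Over $U$ this stack is smooth and the divisor has relative normal crossings. If $N\ne\emptyset$, the generic fiber of $\Mbar^r_N$ dominates the Satake compactification.
\end{MainTheorem}

Our compactification is of the same kind as Lafforgue's compactification of the moduli of shtukas: its boundary points have finite automorphism group schemes, which need not be reduced. We do not prove that a smooth compactification exists as a scheme, so for $A=\Fq[T]$ the theorem of \cite{FKS} remains stronger. The stack suffices for \'etale cohomology. We deduce that the cohomology sheaves of the scheme $M^r_N|_U$, with or without compact support, are locally constant on $U$ (Corollary \ref{cohomology}).

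The proof starts from Drinfeld's description of a Drinfeld module as a shtuka with a flag at $\infty$, and takes a closure inside Lafforgue's stack of \emph{iterated shtukas} \cite{L1}. Two kinds of singularities may arise. Those caused by the flag are modeled on the closure of a Borel subgroup in the space of complete homomorphisms, and we reduce them to toric singularities in \S1. Those caused by the level are difficult for general shtukas, because the \emph{degenerators} of a boundary point may meet $N$; see \cite[\S3.1]{L3}. The key observation is that in a limit of Drinfeld modules every degenerator lies at $\infty$ (Proposition \ref{degenerators}). This lets us write down charts for the level cover, even when $N$ is not reduced and the characteristic meets $N$.

\section{Toric resolution of a degenerating graph}

\subsection{Monomial isomorphisms}
Let $Q$ be a finitely generated saturated monoid that spans a lattice. Let $T_Q$ be the torus with this character lattice, and put $\sA_Q=[\Spec\Fq[Q]/T_Q]$. A \emph{$Q$-toroidal stack} is an algebraic stack $S$ of finite type over $\Fq$ with a smooth morphism $S\to\sA_Q$. It is normal. Each $m\in Q$ defines an effective Cartier divisor $D(m)$ on $S$, and the complement $S^\circ$ of these divisors is dense.

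Let $V,V'$ be vector bundles of rank $n$ on $S$, and let $u$ be an isomorphism between their restrictions to $S^\circ$. We call $u$ \emph{monomial of type} $(m_1,\dots,m_{n-1})\in Q^{n-1}$ if, locally in the smooth topology, there are bases of $V$ and $V'$ in which
\[
u=\diag(d_1,\dots,d_n),\qquad \divi(d_{k+1}/d_k)=D(m_k).
\]
The product $d_1\cdots d_k$ generates the fractional ideal of $k\times k$ minors of $u$. Hence the divisors $\divi(d_k)$ do not depend on the bases.

Over $S^\circ$, the map $u$ identifies the flag bundles of $V$ and $V'$. We want to resolve the closure of its graph. In the universal case this closure is the degeneration of the diagonal of the flag variety studied by Brion and Polo \cite{BP}. We treat one step of the flag at a time, and the elementary divisors will interlace as in a Gelfand--Tsetlin pattern.

\subsection{The graph on lines}
Assume $n\geqslant2$. Let $Q'$ be obtained from $Q$ by adjoining elements $\alpha_k,\beta_k$ with $\alpha_k+\beta_k=m_k$ for $1\leqslant k<n$. It consists of the elements $m+\sum n_k\alpha_k$ of $Q^{\rm gp}\oplus\mathbb Z^{n-1}$ such that $m+\sum_{k\in I}n_km_k\in Q$ for every subset $I$. In particular it is saturated.

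\begin{lemma}\label{lines}
There is a $Q'$-toroidal stack $P$, projective over $S$, with line subbundles $L\subset V_P$ and $L'\subset V'_P$, such that the following hold.
\begin{enumerate}[\rm(1)]
\item The toroidal structures are compatible with $Q\subset Q'$. The open set $P^\circ$ is the inverse image of $S^\circ$. It is the bundle of lines $L$ in $V|_{S^\circ}$, and $L'=u(L)$ on it.
\item The induced map $V_P/L\dashrightarrow V'_P/L'$ is monomial of type $(\alpha_k+\beta_{k+1})_{1\leqslant k\leqslant n-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a non-zero vector $x\in V$ over $S^\circ$, define
\[
\psi_k(x):\textstyle\bigwedge^{k-1}V\to\bigwedge^kV',\qquad
\omega\mapsto(\bigwedge^ku)(x\wedge\omega).
\]
Let $P$ be the closure of the image of $([\psi_1],\dots,[\psi_n])$ in the product of the corresponding projective bundles over $S$. The first of these is $\mathbb P(V')$ and the last is $\mathbb P(V)$, which gives $L'$ and $L$. The construction commutes with flat base change. For the local study we may thus assume that $S$ is an integral affine scheme over $\overline{\mathbb F}_q$, and that $u$ is diagonal in bases $(e_i)$, $(e'_i)$. Put $\lambda_k=d_{k+1}/d_k$.

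We first describe one chart. The non-zero entries of $\psi_k(x)$ are $\pm d_Ix_i$, where $\#I=k$, $i\in I$ and $d_I=\prod_{j\in I}d_j$. Let $C\subset P$ be the open set on which the homogeneous coordinate $d_1\cdots d_kx_k$ of $[\psi_k]$ is non-zero for every $k$. Put
\[
a_k=\frac{x_k}{x_{k+1}},\qquad b_k=\frac{d_{k+1}x_{k+1}}{d_kx_k}.
\]
These functions occur among the ratios $d_Ix_i/(d_1\cdots d_kx_k)$. Conversely, each such ratio is a monomial in the $a$'s and $b$'s. To see this, write it as the product of $d_I/(d_1\cdots d_k)$ and $x_i/x_k$ if $i\leqslant k$, and as the product of $d_{I\setminus i}/(d_1\cdots d_{k-1})$ and $d_ix_i/(d_kx_k)$ if $i>k$. Therefore
\begin{equation}\label{chart}
C=\Spec\mathscr O_S[a_1,b_1,\dots,a_{n-1},b_{n-1}]/(a_kb_k-\lambda_k)_k.
\end{equation}
There are no further relations, as this algebra is free over $\mathscr O_S$ and has the correct generic fiber.

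Next we show that translates of $C$ cover $P$. Take $z\in P$ and a valuation $v$ of the function field centered at $z$. For constants $c_{ij}\in\overline{\mathbb F}_q$, define a matrix $h$ by
\[
h_{ij}=c_{ij}\quad(j\leqslant i),\qquad h_{ij}=c_{ij}d_j/d_i\quad(j>i).
\]
Both $h$ and $uhu^{-1}$ have regular entries. Their common determinant is a polynomial in the $c_{ij}$ in which $\prod c_{ii}$ has coefficient $1$. For general constants they therefore define an automorphism of $(V,V',u)$, and hence of $P$, over a neighborhood of the image of $z$. For general constants the vector $y=hx$ also satisfies
\[
v(y_i)=\min_j\bigl(v(x_j)+\max(0,v(d_j)-v(d_i))\bigr).
\]
Since $v(d_i)$ is non-decreasing in $i$, we see that $v(y_i)$ is non-increasing and $v(d_iy_i)$ is non-decreasing. Thus $hz\in C$.

On $C$, the vectors
\[
f_k=\sum_{i\leqslant k}\frac{x_i}{x_k}e_i\quad(1\leqslant k\leqslant n),\qquad
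f'_k=\sum_{i>k}\frac{d_ix_i}{d_{k+1}x_{k+1}}e'_i\quad(0\leqslant k<n)
\]
are bases of $V$ and $V'$, with $L=\langle f_n\rangle$ and $L'=\langle f'_0\rangle$. For $1\leqslant k<n$ we have
\[
u(f_k)\equiv-d'_kf'_k \pmod{f'_0},\qquad d'_k=d_kb_k=d_{k+1}/a_k.
\]
So the map on the quotients is diagonal, and $d'_{k+1}/d'_k=a_kb_{k+1}$.

The same holds on each translate of $C$. Being determined by ideals of minors, the divisors $\divi(d_{k+1}/d'_k)$ and $\divi(d'_k/d_k)$ glue to effective Cartier divisors on the original stack $P$, with sum $D(m_k)$. They define a morphism $P\to S\times_{\sA_Q}\sA_{Q'}$. In our local situation the target is $[C/\mathbb G_m^{n-1}]$ by \eqref{chart}, and the morphism restricts to the quotient map on $C$. It is therefore smooth. This gives the toroidal structure, and both assertions follow.
\end{proof}

\subsection{The graph on flags}
We write $\Fl(V)$ for the bundle of complete flags in $V$.

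\begin{proposition}\label{flags}
Let $u_j:V_j\dashrightarrow V'_j$ be finitely many monomial isomorphisms on a toroidal stack $S$. Let $S^{\rm fl}$ be the fiber product over $S$ of all the $\Fl(V_j)$ and $\Fl(V'_j)$. There is a proper representable morphism $\tilde S\to S^{\rm fl}$ such that:
\begin{enumerate}[\rm(1)]
\item over $S^\circ$, it is an isomorphism onto the closed substack where each $u_j$ carries the flag of $V_j$ to the flag of $V'_j$;
\item $\tilde S$ is smooth over $\Fq$, and the complement of the inverse image of $S^\circ$ is a strict normal crossing divisor.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma \ref{lines} to one $u_j$, then to the map on the quotients, and so on until the rank is one. The other isomorphisms stay monomial after pull-back, so we can treat them in turn. We obtain a toroidal stack $P\to\sA_{Q''}$ with a proper representable morphism to $S^{\rm fl}$ satisfying (1). Choose a toric resolution $\Sigma\to\Spec\Fq[Q'']$ and put $\tilde S=P\times_{\sA_{Q''}}[\Sigma/T_{Q''}]$. This is smooth over $[\Sigma/T_{Q''}]$, which gives (2).
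\end{proof}

\section{Elliptic sheaves and iterated shtukas}

\subsection{Elliptic sheaves}\label{elliptic}
Let $g$ be the genus of $X$, let $\kappa$ be the residue field at $\infty$, and put $\delta=[\kappa:\Fq]$ and $d=r(g-1)$. On $X\times S$ we write $\tau$ for pull-back by $\mathrm{id}_X\times\mathrm{Frob}_S$, where $\mathrm{Frob}_S$ is the $q$-th power map. If $S$ is a $\kappa$-scheme, then $\infty\times S$ is the disjoint union of sections $\infty_j$, $j\in\mathbb Z/\delta$, with $\infty_0$ the structural one and $\tau\infty_j=\infty_{j+1}$.

A \emph{modification at} $o:S\to X$ is an injection of vector bundles on $X\times S$ whose cokernel is a line bundle on the graph of $o$. A \emph{chain} over a $\kappa$-scheme $S$ is a sequence of rank $r$ bundles $(\sF_i)_{i\in\mathbb Z}$ on $X\times S$ with modifications $\sF_i\subset\sF_{i+1}$ at $\infty_i$, such that $\sF_{i+r\delta}=\sF_i(\infty)$ and $\deg\sF_0=d$. An \emph{elliptic sheaf} with characteristic $o:S\to\Spec A$ consists of a morphism $S\to\Spec\kappa$, a chain, and modifications $\tau\sF_i\to\sF_{i+1}$ at $o$ that commute with the inclusions.

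We write $M^r$ for $M^r_\emptyset$ and use the following results of Drinfeld.
\begin{enumerate}[(D1)]
\item $M^r$ is the stack of elliptic sheaves. Over $U$, a level $N$ structure is a basis of $\sF_0|_{N\times S}$ fixed by the isomorphism $\tau\sF_0|_{N\times S}\cong\sF_0|_{N\times S}$ (\cite{D2}, \cite[\S3]{BS}).
\item $M^r_N$ is regular, of finite type and flat over $\Spec A$. The morphism $M^r_N\to M^r$ is finite flat, and is a $\GL_r(\mathscr O_N)$-torsor over $U$ (\cite[\S5]{D1}).
\end{enumerate}
Drinfeld states (D2) for levels containing two points. The statement for stacks follows by adding an auxiliary level.

\subsection{Complete homomorphisms}\label{complete}
We recall \cite[\S1, Proposition 1 and Corollaire 2]{L1}. Let $\Omega$ be the closure in $\mathbb A^{r-1}\times\prod_{k=1}^r(\mathrm{End}(\bigwedge^k\mathbb A^r)\setminus0)$ of the set of $(\lambda;u_1,\dots,u_r)$ with $u_1$ and all $\lambda_k$ invertible and
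\[
\textstyle\bigwedge^ku_1=\lambda_1^{k-1}\lambda_2^{k-2}\cdots\lambda_{k-1}\,u_k.
\]
It is smooth over $\mathbb A^{r-1}$. Suppose that $\lambda_s=0$ for $s\in\{s_1<\dots<s_m\}$, which we call the \emph{breaks}, and that $\lambda_s=1$ otherwise. Put $s_0=0$ and $s_{m+1}=r$. The fiber of $\Omega$ over $\lambda$ represents the functor of the following data:
\begin{itemize}
\item a decreasing filtration of the source by subbundles $K_{s_j}$ of corank $s_j$;
\item an increasing filtration of the target by subbundles $I_{s_j}$ of rank $s_j$;
\item isomorphisms $K_{s_{j-1}}/K_{s_j}\cong\gr_j:=I_{s_j}/I_{s_{j-1}}$.
\end{itemize}
For a break $s$, the map $u_s$ has rank one, and is induced by the resulting isomorphism from the determinant of the quotient by $K_s$ to $\det I_s$.

By this description, $\GL_r\times\GL_r$ acts on each fiber of $\Omega$ transitively with smooth orbit maps. Hence every point of $\Omega$ is, locally in the smooth topology, a translate of the diagonal one with $u_1=\diag(1,\lambda_1,\lambda_1\lambda_2,\dots)$.

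Let $\sA=[\mathbb A^{r-1}/\mathbb G_m^{r-1}]$ be the stack of line bundles $L_1,\dots,L_{r-1}$ with sections $\ell_1,\dots,\ell_{r-1}$. For rank $r$ bundles $V,V'$ on a scheme over $\sA$, a \emph{complete homomorphism} $u:V\Rightarrow V'$ is a family of maps
\[
u_k:\textstyle\bigwedge^kV\otimes\bigotimes_{i<k}L_i^{(q-1)(k-i)}\to\bigwedge^kV'
\]
which, in local trivializations, is a point of $\Omega$ with $\lambda_k=\ell_k^{q-1}$.

\subsection{Lafforgue's compactification}
An \emph{iterated pre-shtuka} of degree $d$ over $S$ is a morphism $S\to\sA$ together with a diagram
\[
\sE\subset\sE'\supset\sE''\overset{u}{\Longleftarrow}\tau\sE
\]
of rank $r$ bundles on $X\times S$, with $\deg\sE=d$. The two inclusions are modifications at points called the pole and the zero, respectively. Where all $\ell_k$ are invertible, this is a shtuka. At a geometric point, $u$ gives filtrations $K_s\subset\tau\sE$ and $I_s\subset\sE''$.

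Let $p:\{0,\dots,r\}\to\mathbb R$ vanish at $0$ and $r$, and put $\Delta(k)=p(k)-p(k-1)$. We call $p$ \emph{$\mu$-convex} if $\Delta(k)-\Delta(k+1)\geqslant\mu$ for $0<k<r$. The following is the part of Lafforgue's construction that we need.

\begin{theorem}[\cite{L1}; \cite{L2}, \S III.1]\label{lafforgue}
For $\mu$ large and $p$ $\mu$-convex, there is an open substack $\Cht^{r,d,p}$ of the stack of iterated pre-shtukas with the following properties.
\begin{enumerate}[\rm(1)]
\item It is proper over $X\times X$ and has finite diagonal. It contains any given quasi-compact family of shtukas of degree $d$ once $\mu$ is large enough.
\item At a geometric point with a break $s$, the subspaces $\tau I_s$ and $K_s$ are complementary at the generic point of the curve.
\item At a geometric point, each subbundle of $\sE''$ of rank $k$ has degree at most $kd/r+p(k)+\nu$, and $\deg I_s\geqslant sd/r+p(s)-\nu$ for each break $s$. Here $\nu$ is a constant independent of $p$.
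\end{enumerate}
\end{theorem}

Property (2) is part of the definition of an iterated shtuka, and (3) is a weakened form of the truncation by $p$. For other proofs of properness, see \cite{ND} and \cite{NV}.

Put $D=N+\infty$. From now on we fix $\mu$ and $p$ such that $\Cht^{r,d,p}$ contains the shtuka $\sF_0\subset\sF_1\supset\tau\sF_0$ of every elliptic sheaf, and such that $\mu>4\nu+2g-2+\deg D$.

\begin{lemma}\label{vanishing}
At each geometric point of $\Cht^{r,d,p}$, we have
\[
H^1\bigl(\sHom(\gr_j,\gr_i)(-D)\bigr)=0\qquad(i<j).
\]
\end{lemma}

\begin{proof}
By (3), a subbundle of $\gr_j$ has slope at most $d/r+\Delta(s_{j-1}+1)+2\nu$, and a quotient bundle of $\gr_i$ has slope at least $d/r+\Delta(s_i)-2\nu$. As $s_i\leqslant s_{j-1}$, the second bound exceeds the first by at least $\mu-4\nu$. Hence $\Hom(\gr_i,\gr_j\otimes\omega_X(D))=0$, and we apply Serre duality.
\end{proof}

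\section{Compactification of the moduli of elliptic sheaves}

\subsection{The stack $Z$ and its local invariants}\label{local}
Let $Z$ be the stack over $\Spec\kappa\times\Spec A$ that classifies a point of $\sA$, a chain $\sF_\bullet$, a modification $\sE''\subset\sF_1$ at $o$, and a complete homomorphism $u:\tau\sF_0\Rightarrow\sE''$, such that
\[
(\sF_0\subset\sF_1\supset\sE''\Leftarrow\tau\sF_0)\in\Cht^{r,d,p}.
\]
To extend $\sF_0\subset\sF_1$ to a chain is to choose flags along the $\infty_j$. Thus $Z$ is a product of flag bundles over a base change of $\Cht^{r,d,p}$. It is proper over $\Spec A$ and has finite diagonal. We do not yet ask that $u$ respect the chain.

We first restrict these data to $\infty$. Let $\sS\to\sA$ be the stack that classifies $\delta$ complete homomorphisms $V_j\Rightarrow V'_j$ between rank $r$ bundles on the base. It is smooth over $\sA$, hence toroidal, and the first components of the complete homomorphisms are monomial by \S\ref{complete}. Proposition \ref{flags} gives $\tilde\sS\to\sS^{\rm fl}$. For $-r\delta\leqslant i\leqslant0$, the subsheaves $\tau\sF_i$ and $\sF_{i+1}$ define complete flags in
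\[
V_j=(\tau\sF_0)|_{\infty_j}\quad\text{and}\quad V'_j=\sF_1|_{\infty_j}=\sE''|_{\infty_j}.
\]
This gives a morphism $Z\to\sS^{\rm fl}$.

Next we restrict to $N$. Since $o$ may meet $N$, this needs some care. A modification at $o$ of bundles of rank $n$ is the same as a pair $(\iota,c)$ of the following kind: $\iota:E''\to E$ has rank at least $n-1$ everywhere, and $c:(\det E'')(o)\cong\det E$ is an isomorphism inducing $\det\iota$. The determinant is a smooth function on matrices of rank at least $n-1$. So these pairs are the sections of a smooth scheme over $X\times S$. For bundles on $N\times S$, we \emph{define} a modification at $o$ to be such a pair.

Let $\sC\to\sA\times\Spec A$ be the stack of rank $r$ bundles $E,E''$ on $N\times S$, with a modification $(\iota,c):E''\to E$ at $o$ and a complete homomorphism $\tau E\Rightarrow E''$. Since $\sF_0=\sF_1$ near $N$, restriction gives a morphism $Z\to\sC$.

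\subsection{Smoothness of restriction}
The next proof adapts the deformation argument of Drinfeld \cite{D3} and Lafforgue \cite[Chapter III]{L2}, which rests on the vanishing of the differential of Frobenius.

\begin{proposition}\label{restriction}
The morphism $Z\to\sC\times_{\sA}\sS^{\rm fl}$ is smooth.
\end{proposition}

\begin{proof}
Let $R\to R_0$ be a surjection of Artin local rings with residue field $k$ and kernel isomorphic to $k$. Take $z_0\in Z(R_0)$ and a lift $w$ to $R$ of its image. The point $w$ includes lifts of $o$ and of the $(L_i,\ell_i)$, and the $\kappa$-algebra structure lifts uniquely.

The Frobenius of $R$ factors through a map $R_0\to R$. Pulling back the chain of $z_0$ along this map gives bundles $\sG_i$ on $X_R$. For \emph{any} lift $\sF_\bullet$ of that chain, we have canonically $\tau\sF_i=\sG_i$.

On $N_R$ we likewise have $\sG_0=\tau E$, where $E$ comes from $w$. At $\infty_j$, choose an isomorphism of flagged modules between the fiber of $\sG_0$ and the module $V_j$ of $w$, lifting the given one. Then $w$ prescribes a bundle $\sE''_D$ on $D_R$ and a complete homomorphism $\sG_0|_{D_R}\Rightarrow\sE''_D$. We extend this pair to $X_R$, compatibly with $z_0$.

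Choose a lift $\sE''$ to $X_R$ of the bundle in $z_0$, with an identification $\sE''|_{D_R}\cong\sE''_D$ lifting the given one. Such choices form a torsor under $H^1(\sEnd(\sE''_k)(-D))$. The complete homomorphisms $\sG_0\Rightarrow\sE''$ are the sections of a smooth $X_R$-scheme, and we have a section over $X_{R_0}\cup D_R$. Let $T$ be the pull-back to $X_k$ of the relative tangent bundle. The obstruction to extending the section lies in $H^1(T(-D))$. Changing $\sE''$ changes the obstruction through the infinitesimal action $\sEnd(\sE''_k)\to T$. If $T'$ denotes the cokernel of this map, right exactness of $H^1$ on a curve shows that it suffices to prove $H^1(T'(-D))=0$.

For this we may assume $k$ algebraically closed. By \S\ref{complete}, the map
\[
\sEnd(\sG_{0,k})\oplus\sEnd(\sE''_k)\to T
\]
is surjective. A local endomorphism of $\sG_{0,k}$ preserving all $K_s$ only moves the graded isomorphisms, so its image also comes from $\sEnd(\sE''_k)$. Thus $T'$ is a quotient of a successive extension of the bundles $\sHom(\gr_j,\gr_i)$ with $i<j$. Lemma \ref{vanishing} gives the vanishing, and we obtain $u:\sG_0\Rightarrow\sE''$.

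Now we lift $\sF_1$. On an affine neighborhood of $N$ and $o$ that avoids $\infty$, lift it as a bundle, identified with $E$ on $N_R$. The pair $(\iota,c)$ is a section of a smooth scheme, given over the union of $N_R$ and the reduction to $R_0$. It extends, because the neighborhood is affine. Away from $o$ the map $\iota$ is an isomorphism, so we can glue to $\sE''$ and get a modification $\sE''\subset\sF_1$ on $X_R$.

Finally, the flags of $w$ in $V'_j=\sF_1|_{\infty_j}$ determine a chain $\sF_\bullet$ lifting that of $z_0$. As $\tau\sF_i=\sG_i$, we have constructed a lift of $z_0$ that maps to $w$.
\end{proof}

\subsection{The stack $Y$}
We define
\[
Y=Z\times_{\sS^{\rm fl}}\tilde\sS,
\]
and let $Y^\circ$ be the open set where all $\ell_k$ are invertible.

\begin{proposition}\label{Y}
The stack $Y$ is proper over $\Spec A$ and has finite diagonal. The morphisms
\[
Y\to\sC\times_{\sA}\tilde\sS\quad\text{and}\quad Y\to\Spec A\times\tilde\sS
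\]
are smooth. Moreover $Y^\circ\cong M^r$, and $Y^\circ$ is dense in the regular stack $Y$.
\end{proposition}

\begin{proof}
The morphism $Y\to Z$ is proper and representable. The first smoothness assertion is a base change of Proposition \ref{restriction}. The second follows because $\sC$ is smooth over $\sA\times\Spec A$. Regularity and density then follow from Proposition \ref{flags}.

A point of $Y^\circ$ is a chain with a modification $\tau\sF_0\to\sF_1$ at $o$ that matches the flags at every $\infty_j$. This means that it carries $\tau\sF_i$ isomorphically to $\sF_{i+1}$ near $\infty$, for all $i$. So it is an elliptic sheaf. Every elliptic sheaf occurs, by the choice of $p$.
\end{proof}

\subsection{Position of the degenerators}
At a break $s$, Theorem \ref{lafforgue}(2) gives transversality only at the generic point of the curve. The point where it fails is Lafforgue's degenerator. On $Y$, the chain forces this point to lie over $\infty$.

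\begin{proposition}\label{degenerators}
Let $s$ be a break of a geometric point of $Y$. Outside $\infty$, the sheaf $I_s$ is a subbundle of $\sF_0=\sF_1$, and
\[
\tau\sF_0=\tau I_s\oplus K_s.
\]
\end{proposition}

\begin{proof}
Work on a smooth chart of $Y$ on which the $L_k$ are trivial, and let $-r\delta\leqslant i\leqslant0$. The map
\[
\textstyle\bigwedge^s\tau\sF_i\overset{u_s}{\longrightarrow}\bigwedge^s\sF_1\big/\bigwedge^s\sF_{i+1}
\]
vanishes over $Y^\circ$. Its target is flat over $Y$, and $Y^\circ$ is schematically dense, so it vanishes everywhere. Thus $u_s$ maps $\bigwedge^s\tau\sF_i$ into $\bigwedge^s\sF_{i+1}$.

Now pass to the geometric point. Let $G_i\subset\sF_i$ be the subbundle with the same generic fiber as $I_s$. The image of $u_s$ lies generically in $\det I_s$, so $u_s$ restricts to maps of line bundles
\[
\theta_i:\tau\det G_i\to\det G_{i+1}.
\]
They are non-zero by Theorem \ref{lafforgue}(2), and they all agree outside $\infty$. By periodicity,
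\[
\sum_{i=1-r\delta}^{0}(\deg G_{i+1}-\deg G_i)=s\delta<r\delta.
\]
The $r\delta$ summands are non-negative integers, so one of them is zero. The corresponding $\theta_i$ is a non-zero map between line bundles of equal degree, hence an isomorphism. Outside $\infty$ it factors as
\[
\tau\det G_0\to\det(\tau\sF_0/K_s)\cong\det I_s\to\det G_0.
\]
Both arrows are therefore isomorphisms there. The second gives $I_s=G_0$, and the first gives the direct sum.
\end{proof}

\section{Level structures on the compactification}

\subsection{Drinfeld level structures on $N$}
Let $\sT^n\to\Spec A$ be the stack of rank $n$ bundles $W$ on $N\times S$ with a modification $(t,c):\tau W\to W$ at $o$, in the sense of \S\ref{local}. It is smooth over $\Spec A$. By Lang's theorem, its restriction to $U$ is $U\times B\GL_n(\mathscr O_N)$. Let $\sT^n_N$ be the normalization of $\sT^n$ in the finite \'etale cover $U\to\sT^n|_U$. It is finite over $\sT^n$ and contains $U$ as a dense open substack.

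\begin{lemma}\label{regular}
The stack $\sT^n_N$ is regular.
\end{lemma}

\begin{proof}
Apply Proposition \ref{Y} in rank $n$. The open substack of $\sC$ where all $\ell_k$ are invertible is $\sT^n$, so the restriction $M^n\to\sT^n$ is smooth. Normalization commutes with smooth base change. By (D1) and (D2), we get
\[
M^n\times_{\sT^n}\sT^n_N=M^n_N,
\]
which is regular. It remains to prove that $M^n\to\sT^n$ is surjective.

Take a point of $\sT^n$ over an algebraically closed field $k$. By smoothness of the scheme of pairs $(t,c)$, it extends to the completion of $X_k$ along $N$. The resulting Frobenius module is trivial if $o\notin N$. If $o\in N$, it is the sum of a trivial one and the Dieudonn\'e module of a one-dimensional formal module of some height $h$, with $1\leqslant h\leqslant n$. The latter is determined by $h$ (\cite[Proposition 1.7]{D1}, \cite[Chapter 2]{Lau}). So we only need Drinfeld modules of rank $n$ with any prescribed characteristic and height.

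By weak approximation, there is a separable extension $F'/F$ of degree $n$ that is totally ramified at $\infty$ and, if $o\in N$, has a place $o'$ over $o$ of local degree $h$. Let $A'$ be the integral closure of $A$ in $F'$. Rank one Drinfeld $A'$-modules exist in every characteristic \cite[\S8]{D1}. Take one whose characteristic extends $o$, and lies at $o'$ if $o\in N$. Its restriction to $A$ is the required module.
\end{proof}

\subsection{Split objects}
For $0\leqslant s<r$, let $\sA_s\subset\sA$ be the open set where $\ell_k$ is invertible for all $k>s$. Put $H_k=(L_1\otimes\dots\otimes L_{k-1})^{-1}$ and $\lambda_k=\ell_k^{q-1}$. We define a morphism
\[
\varepsilon_s:\sA_s\times\sT^{r-s}\to\sC
\]
by the following bundles and maps on $N\times S$:
\begin{gather*}
E=H_1\oplus\dots\oplus H_s\oplus(H_{s+1}\otimes W),\\
E''=H_1\oplus\dots\oplus H_s\oplus(H_{s+1}\otimes\tau W),\\
\iota=\mathrm{id}\oplus t,\qquad
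u_1=\diag(1,\lambda_1,\dots,\lambda_1\cdots\lambda_{s-1},\ \lambda_1\cdots\lambda_s\cdot\mathrm{id}_{\tau W}).
\end{gather*}
Here $\lambda_1\cdots\lambda_{k-1}$ is a map from $\tau H_k=H_k^q$ to $H_k$. Since $\lambda_k$ is invertible for $k>s$, this $u_1$ is the first component of a diagonal complete homomorphism.

\begin{example}
Let $r=2$ and $s=1$, and let $N$ be a rational point different from $o$. Consider the family
\[
u_1=\begin{pmatrix}1&y\\0&\ell^{q-1}\end{pmatrix},\qquad u_2=1
\]
over the $(y,\ell)$-plane. The change of basis $\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ makes it diagonal exactly when
\[
x^q-\ell^{q-1}x+y=0.
\]
This cover is \'etale for $\ell\neq0$ and wildly ramified along $\ell=0$. It is nevertheless smooth, with coordinates $(x,\ell)$, because $y$ is a free parameter. Proposition \ref{restriction} provides such parameters in general.
\end{example}

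\begin{lemma}\label{split}
{\rm(1)} The morphism $\varepsilon_s$ is affine and of finite type.

{\rm(2)} Let $y$ be a geometric point of $Y$, and let $s$ be its largest break, with $s=0$ if there is none. The fiber of $\varepsilon_s$ over the image of $y$ is non-empty and finite.
\end{lemma}

\begin{proof}
(1) The open immersion $\sA_s\subset\sA$ is affine, so we work over $\sA_s$. Fix an object of $\sC$. To give $W$ and a decomposition of $E$ as above is to give a map $\bigoplus_{k\leqslant s}H_k\to E$ with a retraction. These data, together with an identification of $E''$ as above, are parametrized by an affine scheme of finite type over the base. It is a closed condition that $u$ and $\iota$ have the stated form, and $(t,c)$ is then determined.

(2) Trivialize the $L_k$ so that each $\ell_k$ is $0$ or $1$. Let $s_1<\dots<s_m=s$ be the breaks, and restrict all bundles to $N$. The ground field is perfect, so there are unique direct summands $E^{s_j}\subset E$ with $\tau E^{s_j}=K_{s_j}$. By Proposition \ref{degenerators}, $\iota$ is injective on $I_s$, and $E=\iota(I_{s_j})\oplus E^{s_j}$ for $j\leqslant m$. Hence
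\[
E=\bigoplus_{j=1}^m\bigl(\iota(I_{s_j})\cap E^{s_{j-1}}\bigr)\oplus E^s,
\qquad E''=I_s\oplus\iota^{-1}(E^s).
\]
Both $\iota$ and $u$ are block diagonal for these decompositions. The graded isomorphisms of $u$ give a bijective Frobenius-linear map on each of the first $m$ summands of $E$. They also identify $\tau E^s$ with $\iota^{-1}(E^s)$, which makes $W=E^s$ an object of $\sT^{r-s}$.

Any point of the fiber induces these same decompositions, since they are determined by the filtrations. Such a point therefore amounts to a basis fixed by Frobenius in each of the first $m$ summands. By Lang's theorem these bases exist, and there are finitely many.
\end{proof}

\subsection{The compactification $\Mbar^r_N$}
Let $\Mbar^r_N$ be the normalization of $Y$ in the finite \'etale cover $M^r_N|_U\to M^r|_U$. The group $\GL_r(\mathscr O_N)$ acts on it over $Y$. By (D2), the inverse image of $Y^\circ$ is $M^r_N$.

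Recall that a \emph{generalized Drinfeld module} is a line bundle with an action of $A$ by additive polynomials whose fibers are Drinfeld modules of positive, possibly varying, rank. For $N\ne\emptyset$, the Satake compactification of $M^r_N\otimes_AF$ is a normal projective $F$-variety. The universal module extends to a generalized Drinfeld module on it, whose Lie algebra has ample dual \cite[\S\S4--5]{P2}.

\begin{theorem}\label{main}
The stack $\Mbar^r_N$ has finite diagonal and is proper and flat over $\Spec A$. Moreover:
\begin{enumerate}[\rm(1)]
\item It is regular, and $\Mbar^r_N\setminus M^r_N$ is a strict normal crossing divisor.
\item Over $U$, it is smooth of relative dimension $r-1$, and the divisor has relative normal crossings.
\item If $N\neq\emptyset$, the universal module extends to a generalized Drinfeld module on $\Mbar^r_N|_U$. The identity of $M^r_N\otimes_AF$ extends to a proper morphism from $\Mbar^r_N\otimes_AF$ to the Satake compactification.
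\end{enumerate}
\end{theorem}

Part (2) is the counterpart of Lafforgue's theorem that the normalized level cover of $\Cht^{r,d,p}$ is smooth where the pole, the zero and the degenerators avoid $N$ (\cite[Chapter III]{L2}, \cite[\S3.1]{L3}).

\begin{proof}[Proof of {\rm(1)} and {\rm(2)}]
The stack $\Mbar^r_N$ is finite over $Y$, so it is proper with finite diagonal. It is flat over $\Spec A$ because it is reduced and $M^r_N|_U$ is dense in it.

For $0\leqslant s<r$, put
\[
J_s=Y\times_{\sC}(\sA_s\times\sT^{r-s}_N).
\]
By Proposition \ref{Y}, this is smooth over $(\sA_s\times\sT^{r-s}_N)\times_\sA\tilde\sS$. So we have a smooth morphism
\begin{equation}\label{model}
J_s\to\sT^{r-s}_N\times\tilde\sS.
\end{equation}
By Lemma \ref{regular} and Proposition \ref{flags}, $J_s$ is regular, and the boundary components of $\tilde\sS$ pull back to regular divisors that meet transversally. Since $\sT^{r-s}_N|_U=U$, these divisors, their intersections and $J_s$ itself are smooth over $U$.

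Over $M^r|_U$, a point of $J_s$ is a basis of $\sF_0|_N$ fixed by Frobenius. So the inverse image of $M^r|_U$ in $J_s$ is $M^r_N|_U$, and it is dense by \eqref{model}. As $J_s$ is normal, the morphism $J_s\to Y$ factors through $\Mbar^r_N$. Let $J'_s\subset J_s$ be the open set where $J_s\to Y$ is quasi-finite. By Lemma \ref{split}(1) and Zariski's main theorem, $J'_s\to\Mbar^r_N$ is an open immersion.

By Lemma \ref{split}(2), the images of the $J'_s$ cover $Y$. Since $Y$ is normal, $\GL_r(\mathscr O_N)$ acts transitively on the geometric fibers of $\Mbar^r_N\to Y$. The translates of the $J'_s$ therefore cover $\Mbar^r_N$. The group preserves the morphisms to $\Spec A$ and $\tilde\sS$, so the properties established for $J_s$ hold everywhere.
\end{proof}

\begin{proof}[Conclusion of the proof of Theorem \ref{main}]
It remains to prove (3). Let $R$ be a local ring of a smooth chart of $\Mbar^r_N|_U$, and let $t_1\cdots t_m=0$ be the boundary. Off the boundary, trivialize the line bundle of the universal module $\phi$. Its non-zero $N$-torsion points are then invertible functions, so each is a unit of $R$ times a Laurent monomial in the $t_i$.

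These functions are totally ordered by divisibility, by the argument of \cite[Lemma 4.7]{BM}. Indeed, divide two distinct ones by their greatest common monomial, to get coprime $f,f'\in R$. Suppose that neither is a unit. Then $f-f'$ is a non-unit which is again a unit times a monomial, so some $t_i$ divides it. This $t_i$ divides neither $f$ nor $f'$, and the equality $f=f'$ in $R/t_i$ contradicts unique factorization.

We can therefore rescale the coordinate so that all non-zero $N$-torsion points have inverses in $R$, and one of them is a unit. This coordinate is unique up to $R^\times$, so the resulting extensions of the line bundle glue.

Let $v$ be a discrete valuation of the fraction field that is non-negative on $R$. After completion and a finite extension, $\phi$ has a stable model at $v$, with a Tate uniformization \cite[\S7]{D1}. In that model the non-zero $N$-torsion points have valuation at most zero. Equality holds for those coming from the module with good reduction, as $N$ is prime to the characteristic. Thus our coordinate differs from a stable one by a unit. Taking valuations at the primes of height one, we see that every $\phi_a$ has coefficients in $R$. Taking a valuation that dominates $R$, we see that the closed fiber has positive rank. This proves the first assertion.

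Fix a non-constant $a\in A$. For a generalized Drinfeld module, the coefficients of the non-linear terms of $\phi_a$ have no common zero. They define a morphism to the weighted projective space $\mathbb P$ over $F$ with weights $q^i-1$, $1\leqslant i\leqslant r\deg a$. On the Satake compactification $M^*$ this morphism is finite, by ampleness. The closure of $M^r_N\otimes_AF$ in $(\Mbar^r_N\otimes_AF)\times_{\mathbb P}M^*$ is therefore finite and birational over the normal stack $\Mbar^r_N\otimes_AF$. It is thus isomorphic to this stack, and it gives the required morphism.
\end{proof}

\subsection{Good reduction of cohomology}
Assume $N\neq\emptyset$, so that $f:M^r_N|_U\to U$ is a smooth morphism of schemes.

\begin{corollary}\label{cohomology}
Let $\Lambda=\mathbb Z/m$ with $m$ prime to $q$. For every $i$, the sheaves $R^if_*\Lambda$ and $R^if_!\Lambda$ are locally constant and constructible, and their formation commutes with base change. In particular, the cohomology of the geometric generic fiber is unramified outside $N$ and $\infty$.
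\end{corollary}

\begin{proof}
Write $f=\bar f\circ j$, where $j$ is the open immersion into $\Mbar^r_N|_U$. By Theorem \ref{main}(2), the complexes $j_!\Lambda$ and $Rj_*\Lambda$ are constructible and universally locally acyclic over $U$, and they commute with base change. This can be checked on a smooth chart, where it is \cite[Th.\ finitude, Appendice]{SGA}. Proper base change and finiteness hold for $\bar f$ \cite{O}. Hence the cohomology sheaves of $R\bar f_*j_!\Lambda$ and $R\bar f_*Rj_*\Lambda$ have the stated properties.

The second complex is $Rf_*\Lambda$. To identify the first, let $\pi$ be the morphism from $\Mbar^r_N|_U$ to its coarse space \cite{KM}. This is a proper algebraic space over $U$ containing $M^r_N|_U$ as an open subspace. By proper base change, $R\pi_*j_!\Lambda$ is the extension of $\Lambda$ by zero. Thus the first complex is $Rf_!\Lambda$.
\end{proof}

\begin{thebibliography}{FKS}

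\bibitem[BM]{BM} E. Bierstone and P. Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. IH\'ES \textbf{67} (1988), 5--42.

\bibitem[BS]{BS} A. Blum and U. Stuhler, \emph{Drinfeld modules and elliptic sheaves}, in: Vector bundles on curves---new directions, Lecture Notes in Math. \textbf{1649}, Springer, 1997.

\bibitem[BP]{BP} M. Brion and P. Polo, \emph{Large Schubert varieties}, Represent. Theory \textbf{4} (2000), 97--126.

\bibitem[D1]{D1} V. G. Drinfeld, \emph{Elliptic modules}, Mat. Sb. \textbf{94} (1974), 594--627.

\bibitem[D2]{D2} V. G. Drinfeld, \emph{Commutative subrings of certain noncommutative rings}, Funct. Anal. Appl. \textbf{11} (1977), 9--12.

\bibitem[D3]{D3} V. G. Drinfeld, \emph{Varieties of modules of $F$-sheaves}, Funct. Anal. Appl. \textbf{21} (1987), 107--122.

\bibitem[FKS]{FKS} T. Fukaya, K. Kato and R. Sharifi, \emph{Toroidal compactifications of the moduli spaces of Drinfeld modules}, arXiv:2008.13376.

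\bibitem[HY]{HY} U. Hartl and C.-F. Yu, \emph{Arithmetic Satake compactifications and algebraic Drinfeld modular forms}, arXiv:2009.13934.

\bibitem[K]{K} M. M. Kapranov, \emph{Cuspidal divisors on the modular varieties of elliptic modules}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{51} (1987), 568--583.

\bibitem[KM]{KM} S. Keel and S. Mori, \emph{Quotients by groupoids}, Ann. of Math. \textbf{145} (1997), 193--213.

\bibitem[L1]{L1} L. Lafforgue, \emph{Une compactification des champs classifiant les chtoucas de Drinfeld}, J. Amer. Math. Soc. \textbf{11} (1998), 1001--1036.

\bibitem[L2]{L2} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. \textbf{147} (2002), 1--241.

\bibitem[L3]{L3} L. Lafforgue, \emph{Chtoucas de Drinfeld, formule des traces d'Arthur--Selberg et correspondance de Langlands}, Proc. ICM 2002, Vol. I; arXiv:math/0212399.

\bibitem[Lau]{Lau} G. Laumon, \emph{Cohomology of Drinfeld modular varieties, Part I}, Cambridge University Press, 1996.

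\bibitem[Le]{Le} T. Lehmkuhl, \emph{Compactification of the Drinfeld modular surfaces}, Mem. Amer. Math. Soc. \textbf{197} (2009).

\bibitem[ND]{ND} T. Ngo Dac, \emph{Compactification des champs de chtoucas et th\'eorie g\'eom\'etrique des invariants}, Ast\'erisque \textbf{313} (2007).

\bibitem[NV]{NV} T. Ngo Dac and Y. Varshavsky, \emph{On compactifications of stacks of shtukas}, arXiv:2612.09544.

\bibitem[O]{O} M. Olsson, \emph{On proper coverings of Artin stacks}, Adv. Math. \textbf{198} (2005), 93--106.

\bibitem[P1]{P1} R. Pink, \emph{On compactification of Drinfeld moduli schemes}, RIMS K\^oky\^uroku \textbf{884} (1994), 178--183.

\bibitem[P2]{P2} R. Pink, \emph{Compactification of Drinfeld modular varieties and Drinfeld modular forms of arbitrary rank}, Manuscripta Math. \textbf{140} (2013), 333--361.

\bibitem[PS]{PS} R. Pink and S. Schieder, \emph{Compactification of a Drinfeld period domain over a finite field}, J. Algebraic Geom. \textbf{23} (2014), 201--243.

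\bibitem[SGA]{SGA} P. Deligne et al., \emph{Cohomologie \'etale} (SGA $4\frac12$), Lecture Notes in Math. \textbf{569}, Springer, 1977.

\end{thebibliography}

\end{document}
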